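\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\mt}{\mathrm t}
\newcommand{\mb}{\mathrm b}
\newcommand{\lam}{\lambda}
\newcommand{\al}{\alpha}

\title[Badly approximable targets for interval exchanges]
{Typical interval exchange orbits have no badly approximable targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for almost every interval exchange $T$ of genus at least two and
almost every point $x$, one has $\liminf_{n\to\infty}n\,|T^nx-y|=0$ for
\emph{every} $y$. For rotations, by contrast, the exceptional points $y$ always
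form a set of full Hausdorff dimension. The statement remains true with an extra
factor $(\log\log n)^s$ if and only if $s<1$. The proof combines an explicit
exchange of four intervals with Rauzy--Veech renormalization.
\end{abstract}

\maketitle

\section{The main theorem and its consequences}

\subsection{Shrinking targets}
A basic question about a dense orbit is how fast it comes near a given point,
and whether some points are approached more slowly than the rest. We study this
question for interval exchanges, which we now define.

Let $\mathcal A$ be an alphabet of $d$ letters. A \emph{permutation} $\pi$ is a
pair of orderings of $\mathcal A$, called the top row and the bottom row. We
always assume that $\pi$ is irreducible: for $0<k<d$, the first $k$ letters of
the two rows form different sets. Given $\lam\in\mathbb R_{>0}^{\mathcal A}$ with
sum $|\lam|$, cut $[0,|\lam|)$ into half-open intervals $I_\al$ of lengths
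$\lam_\al$, in the order of the top row. The interval exchange $T=T_{\pi,\lam}$
rearranges them in the order of the bottom row. It translates $I_\al$ by
$\sum_\beta\Omega_{\al\beta}\lam_\beta$, where $\Omega$ is an antisymmetric
matrix with entries $0,\pm1$ that depends only on $\pi$. The rank of $\Omega$ is
$2g$, where $g$ is the \emph{genus} of $\pi$. Rotations have genus one, and the
permutation reversing $d$ letters has genus $\lfloor d/2\rfloor$. We write
$\Delta=\{\lam\in\mathbb R_{>0}^{\mathcal A}:|\lam|=1\}$.

A point $y$ is a \emph{badly approximable target} for the orbit of $x$ if
\[
\liminf_{n\to\infty}n\,|T^nx-y|>0 .
\]
Our main result says that in higher genus a typical orbit has no such target.

\begin{thm}[Typical orbits have no bad targets]\label{thm:main}
Let $\pi$ have genus at least two. For Lebesgue almost every
$(\lam,x)\in\Delta\times[0,1)$ and every $s<1$, the map $T=T_{\pi,\lam}$ satisfies
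\[
\liminf_{n\to\infty}\;n(\log\log n)^s\,|T^nx-y|=0
\qquad\text{for all }y\in[0,1].
\]
\end{thm}

The range of $s$ cannot be enlarged.

\begin{thm}[The exponent is optimal]\label{thm:sharp}
Let $\pi$ have genus at least two. There is $c>0$ such that, for almost every
$\lam\in\Delta$ and every $x\in[0,1)$, some $y\in[0,1]$ satisfies
\[
\liminf_{n\to\infty}\;n\log\log n\;|T^nx-y|\ge c .
\]
\end{thm}

We compare these statements with earlier work. Khintchine \cite{Khi} proved that
every orbit of every rotation has badly approximable targets. They form a set of
Hausdorff dimension one \cite{BHKV}, which is winning for Schmidt's game
\cite{Tse} and is null when the rotation is irrational \cite{Kim}. The last
property is known to extend to interval exchanges. Boshernitzan and Chaika
\cite{BC} showed that, for an ergodic interval exchange,
$\liminf n|T^nx-y|=0$ for almost every pair $(x,y)$. Chaika \cite{Cha} obtained a
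Khintchine-type theorem for almost every $T$, every $x$ and almost every $y$, and
Marchese \cite{Mar} obtained one in which $x$ and $y$ are singular points.

These results leave open whether the null set of badly approximable targets is
nonempty, as it is for rotations. Theorem~\ref{thm:main} answers this in the
negative. The answer also differs from the one for independent uniform points on
the circle, which by Shepp's covering criterion \cite{She} almost surely do have
badly approximable targets. The closest analogue that we know is in higher rank:
Shapira \cite{Sha} proved that almost every pair of real numbers satisfies the
inhomogeneous Littlewood property for all shifts.

\subsection{Translation flows and generic orbits}
For a translation surface, let $\phi_t$ be the vertical flow and
$\operatorname{dist}$ the flat distance.

\begin{cor}[Translation flows]\label{cor:flow}
In any stratum of translation surfaces of genus at least two, Masur--Veech almost
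every surface $X$ has the following property. For almost every $x\in X$, every
$y\in X$ and every $s<1$,
\[
\liminf_{t\to\infty}\;t(\log\log t)^s\operatorname{dist}(\phi_tx,y)=0 .
\]
\end{cor}

Orbits that are generic in the sense of Baire do even better.

\begin{thm}[Generic orbits]\label{thm:baire}
Let $\pi$ have genus at least two. For a residual set of
$(\lam,x)\in\Delta\times[0,1)$, every $s<1$ and every $y\in[0,1]$,
\[
\liminf_{n\to\infty}\;n(\log n)^s\,|T^nx-y|=0 .
\]
\end{thm}

For $s>1$ this holds for no sequence at all, by the Borel--Cantelli lemma.

\subsection{Outline of the argument}
The heart of the proof is a single finite configuration. For every large $L$ we
find an exchange $S$ of four intervals and a point $x_0$ such that the intervals
of radius $4/(L(n+1))$ around the points $S^nx_0$, $n<N$, cover $[0,1]$. Here
$\log N=O(L\log^2L)$.

As in Keane's non-ergodic examples \cite{Kea}, the map $S$ has at each scale two
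almost invariant Rokhlin towers. We use one of them to store the part of the
interval that has been covered already. Mass passes into it from the other tower
only through a third tower, of area $O(1/L)$, and one passage of the orbit covers
that tower entirely. After about $L\log L$ scales all the mass has been
transferred. A rotation has only two towers, which leaves no room for this.

The covering survives a perturbation of size $N^{-3}$, even one that adds further
short intervals. So whenever renormalization brings a pair $(T,x)$ that close to
$(S,x_0)$, a piece of the orbit of $x$ approximates all targets at once. By time
$n$ there have been about $\log n$ opportunities for this, which allows us to take
$L$ almost as large as $\log\log n$. The scheme of finding one open set that deals
with all targets, and then invoking recurrence, is also that of \cite{Sha}.

\subsection{Organization}
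Section~\ref{sec:model} constructs the four-interval example, and
Section~\ref{sec:copy} transplants it to small scales of an arbitrary interval
exchange of genus at least two. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:proof}. Corollary~\ref{cor:flow} and Theorem~\ref{thm:baire} are
proved in Section~\ref{sec:appl}. Section~\ref{sec:sharp} contains the proof of
Theorem~\ref{thm:sharp} and shows that the hypotheses of the main theorem are
needed.

\section{An orbit that covers the interval}\label{sec:model}

Let $\pi_4$ be the permutation with top row $\sA\sB\sC\sD$ and bottom row
$\sD\sC\sB\sA$. The aim of this section is the following statement.

\begin{prop}[The model]\label{prop:model}
For each integer $L\ge10$ there are an integer $N=N(L)\ge L^5$ with
$\log N=O(L\log^2L)$, an exchange $S$ of $[0,1)$ with permutation $\pi_4$ whose
four lengths are positive multiples of $1/N$, and an odd multiple $x_0\in[0,1)$ of
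$1/(2N)$, with the following property. For every letter $\al$ and every
$y\in\overline{I_\al}$ there is $0\le n<N$ such that
\[
S^nx_0\in I_\al\qquad\text{and}\qquad|S^nx_0-y|\le\frac4{L(n+1)} .
\]
\end{prop}

\subsection{Induction and towers}
We recall the Rauzy--Veech induction; see \cite{Rau,Vee,Yoc}. Let $u$ and $v$ be
the last letters of the top and bottom rows, and assume $\lam_u\ne\lam_v$. The
first return map of $T$ to $[0,|\lam|-\min(\lam_u,\lam_v))$ is an interval
exchange on the same alphabet. It is obtained by one of two moves.
\begin{itemize}
\item[($\mt$)] If $\lam_u>\lam_v$, replace $\lam_u$ by $\lam_u-\lam_v$, and in the
bottom row move $v$ to the place just after $u$.
\item[($\mb$)] If $\lam_v>\lam_u$, replace $\lam_v$ by $\lam_v-\lam_u$, and in the
top row move $u$ to the place just after $v$.
\end{itemize}
A sequence of moves is a \emph{path}. Along a path we attach a word $W_\al$ to
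each letter, starting from $W_\al=\al$. The move $\mt$ replaces $W_v$ by $W_vW_u$,
and the move $\mb$ replaces $W_u$ by $W_vW_u$. At the end of a path $\gamma$, let
$M_\gamma(\al,\beta)$ be the number of occurrences of $\beta$ in $W_\al$, and let
$h_\al$ be the length of $W_\al$. The matrix $M_\gamma$ has determinant one.

The length vectors whose induction begins with $\gamma$ are exactly the vectors
$\lam=M_\gamma^{T}\lam'$ with $\lam'>0$. For such $\lam$, the first return map to
the \emph{base} $[0,|\lam'|)$ exchanges intervals $I'_\al$ of lengths $\lam'_\al$.
The points of $I'_\al$ return after $h_\al$ steps, and $W_\al$ is their itinerary.
The intervals $T^jI'_\al$, $0\le j<h_\al$, are translates of $I'_\al$. They are the
\emph{levels} of the \emph{tower} $\al$, which has \emph{height} $h_\al$ and
\emph{width} $\lam'_\al$. The levels of all the towers partition $[0,|\lam|)$, so
\begin{equation}\label{eq:area}
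\sum_\al h_\al\lam'_\al=|\lam| .
\end{equation}
Each level lies in one of the intervals $I_\beta$, and the partition into levels
becomes finer as the path is extended.

\subsection{A family of loops}

\begin{lem}\label{lem:loop}
For integers $p,q\ge1$, the path $\mb^{3p}\,\mt\,\mb\,\mt^q\,\mb\,\mt\,\mt$ leads
from $\pi_4$ to itself. Its words are
\begin{align*}
W_\sA&=\sA^{p+1}\sD, &
W_\sB&=\sA^p\sB\,(\sA^p\sC)^{q}\,\sA^p\sB\,\sA^p\sD,\\
W_\sD&=\sA^p\sB\,\sA^p\sD, &
W_\sC&=\sA^p\sB\,(\sA^p\sC)^{q+1}\,\sA^p\sB\,\sA^p\sD .
\end{align*}
\end{lem}

\begin{proof}
Put $\hat\sB=\sA^p\sB$, $\hat\sC=\sA^p\sC$ and $\hat\sD=\sA^p\sD$. The moves act
as follows.
\[
\begin{array}{c|c|l}
\text{moves}&\text{top / bottom afterwards}&\text{new words}\\\hline
\mb^{3p}&\sA\sB\sC\sD\,/\,\sD\sC\sB\sA&
 W_\sB=\hat\sB,\ W_\sC=\hat\sC,\ W_\sD=\hat\sD\rule{0pt}{13pt}\\
\mt&\sA\sB\sC\sD\,/\,\sD\sA\sC\sB&W_\sA=\sA\hat\sD\\
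\mb&\sA\sB\sD\sC\,/\,\sD\sA\sC\sB&W_\sD=\hat\sB\hat\sD\\
\mt^q&\sA\sB\sD\sC\,/\,\sD\sA\sC\sB&W_\sB=\hat\sB\hat\sC^q\\
\mb&\sA\sB\sC\sD\,/\,\sD\sA\sC\sB&W_\sC=\hat\sB\hat\sC^{q+1}\\
\mt&\sA\sB\sC\sD\,/\,\sD\sB\sA\sC&W_\sB=\hat\sB\hat\sC^q\hat\sB\hat\sD\\
\mt&\sA\sB\sC\sD\,/\,\sD\sC\sB\sA&W_\sC=\hat\sB\hat\sC^{q+1}\hat\sB\hat\sD
\end{array}
\]
The last word listed for each letter is the one in the statement.
\end{proof}

What matters is that $\sC$ occurs in neither $W_\sA$ nor $W_\sD$. Mass can
therefore leave the tower $\sC$ only by way of the tower $\sB$.

\subsection{Construction of the model}
Fix $L\ge10$ and put
\[
q=L^4,\qquad K=2+\lceil(L+3)\log(3L)\rceil .
\]
We concatenate $K$ loops as in Lemma~\ref{lem:loop}, with parameters
$(p_0,q),\dots,(p_{K-1},q)$. Let $\sA_k,\sB_k,\sC_k,\sD_k$ be the towers after $k$
loops, and $a_k,b_k,c_k,d_k$ their heights, so that $a_0=b_0=c_0=d_0=1$. We choose
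\[
p_k=\lceil Ld_k/a_k\rceil .
\]
By Lemma~\ref{lem:loop},
\begin{align*}
a_{k+1}&=(p_k+1)a_k+d_k,&
b_{k+1}&=d_{k+1}+p_ka_k+b_k+q(p_ka_k+c_k),\\
d_{k+1}&=2p_ka_k+b_k+d_k,&
c_{k+1}&=b_{k+1}+p_ka_k+c_k .
\end{align*}
Hence $a_k\le d_k\le b_k\le c_k$ for all $k$. It follows that
\begin{equation}\label{eq:h1}
Ld_k\le p_ka_k\le(L+1)d_k,\qquad Ld_k\le a_{k+1}\le(L+3)d_k ,
\end{equation}
and, since $d_{k+1}\le2(p_ka_k+c_k)$,
\begin{equation}\label{eq:h2}
b_{k+1}\ge qb_k,\qquad b_k\le d_{k+1}\le2b_{k+1}/q .
\end{equation}
Also $c_{k+1}\le(q+4)(p_ka_k+c_k)\le L^6c_k$, so $c_K\le L^{6K}$.

Let $M=Lqb_K$ and $N=Ma_K+b_K+c_K+d_K$. Then $L^5\le N\le L^{12K+6}$, so that
$\log N=O(L\log^2L)$. We define $S$ by requiring that it follow our path and that
the final widths be
\[
\big(\lam^K_\sA,\lam^K_\sB,\lam^K_\sC,\lam^K_\sD\big)=\tfrac1N\,(M,1,1,1).
\]
By \eqref{eq:area}, $S$ is an exchange of $[0,1)$. The widths $\lam^k$ after $k$
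loops are positive multiples of $1/N$, and Lemma~\ref{lem:loop} gives
\begin{equation}\label{eq:widths}
\begin{aligned}
\lam^k_\sA&=(p_k+1)\lam^{k+1}_\sA
 +p_k\big((q+3)\lam^{k+1}_\sB+(q+4)\lam^{k+1}_\sC+2\lam^{k+1}_\sD\big),\\
\lam^k_\sB&=2\lam^{k+1}_\sB+2\lam^{k+1}_\sC+\lam^{k+1}_\sD,\\
\lam^k_\sC&=q\lam^{k+1}_\sB+(q+1)\lam^{k+1}_\sC,\\
\lam^k_\sD&=|\lam^{k+1}| .
\end{aligned}
\end{equation}
By \eqref{eq:area} and the ordering of the heights,
\begin{equation}\label{eq:triv}
|\lam^k|\le1/a_k,\qquad\lam^k_\sB+\lam^k_\sC\le1/b_k .
\end{equation}

\begin{lem}[Thin towers]\label{lem:thin}
We have $\lam^k_\sB\le2/(Lb_k)$ for $1\le k\le K-1$, and
\[
\lam^1_\sA\le\frac1{La_1},\qquad\lam^1_\sD\le\frac2{La_2},\qquad
\lam^{K-1}_\sC\le\frac3{Lb_K}.
\]
\end{lem}

\begin{proof}
We have $\lam^{K-1}_\sB=5/N$ and $\lam^{K-1}_\sC=(2q+1)/N$. As $N\ge Lqb_K$, the
two bounds at stage $K-1$ follow. For $k\le K-2$, \eqref{eq:h1} and \eqref{eq:h2}
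give $a_{k+2}\ge Ld_{k+1}\ge Lb_k$. Hence, by \eqref{eq:widths} and
\eqref{eq:triv},
\[
\lam^k_\sB\le\frac2{b_{k+1}}+\frac1{a_{k+2}}
\le\Big(\frac2q+\frac1L\Big)\frac1{b_k}\le\frac2{Lb_k}.
\]

Next let $u_k=a_k\lam^k_\sA\le1$ be the area of $\sA_k$. The expression
multiplying $p_k$ in the large parentheses of \eqref{eq:widths} is at most
$\lam^k_\sC+2\lam^k_\sB\le2/b_k$. Moreover $(p_k+1)a_k=a_{k+1}-d_k$. So for
$1\le k<K$,
\[
u_k\le\Big(1-\frac{d_k}{a_{k+1}}\Big)u_{k+1}+\frac{2p_ka_k}{b_k}
\le\Big(1-\frac1{L+3}\Big)u_{k+1}+\frac{4(L+1)}q .
\]
Iterating, we obtain for $k=1,2$
\[
u_k\le e^{-(K-2)/(L+3)}+\frac{4(L+1)(L+3)}{L^4}
\le\frac1{3L}+\frac3{5L}\le\frac1L .
\]
The case $k=1$ is the bound on $\lam^1_\sA$. Finally,
\begin{equation}\label{eq:a2}
a_2\le(L+3)d_1\le2(L+3)b_1/q\le b_1/2 ,
\end{equation}
and therefore
$\lam^1_\sD=|\lam^2|\le\lam^2_\sA+\lam^1_\sB\le1/(La_2)+2/(Lb_1)\le2/(La_2)$.
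\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
By Lemma~\ref{lem:loop}, a point that climbs $\sB_{k+1}$ starts by climbing
$\sA_k$ exactly $p_k$ times, and then climbs $\sB_k$. So for $3\le k\le K$ the
passage through $\sB_k$ begins with passages through
\begin{equation}\label{eq:prefix}
\sA_{k-1}^{p_{k-1}}\cdots\sA_3^{p_3}\,\sA_2^{p_2}\,\sB_2 .
\end{equation}
Follow the orbit of the midpoint of the lowest level of $\sB_K$, and let $x_0$ be
its position at the start of the last of the $p_2$ passages through $\sA_2$ in
\eqref{eq:prefix}. It is an odd multiple of $1/(2N)$.

Call a level $J$, of any stage, \emph{swept} if $S^nx_0\in J$ for some $0\le n<N$
with $(n+1)|J|\le4/L$. Call a set \emph{covered} if it is contained in the union
of the swept levels. Each level lies in a single $I_\al$, so it is enough to show
that $[0,1)$ is covered. All the times that we use are smaller than $b_K\le N$,
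and the widths are bounded by Lemma~\ref{lem:thin}.

\smallskip
\noindent\textbf{Step 1.} \emph{The towers $\sA_1,\sB_1,\sD_1$ are covered.}
The orbit of $x_0$ first climbs $\sA_2$ and then $\sB_2$. In terms of the towers
of stage one, it begins with $\sA_1^{p_1+1}\sD_1\sA_1^{p_1}\sB_1$. It therefore
visits every level of $\sA_1$ before time $a_1$, and every level of $\sD_1$ before
time $a_2$. By \eqref{eq:a2} it visits every level of $\sB_1$ before time
$a_2+p_1a_1+b_1\le2b_1$. All these levels are swept.

\smallskip
\noindent\textbf{Step 2.} \emph{The towers $\sA_k,\sB_k,\sD_k$ are covered for all
$1\le k\le K-1$.} Let $k\ge2$ and assume this for the smaller indices. By
Lemma~\ref{lem:loop},
\[
\sA_k\cup\sD_k\subset\sA_{k-1}\cup\sB_{k-1}\cup\sD_{k-1},
\]
so $\sA_k$ and $\sD_k$ are covered. Every level of $\sB_2$ is visited before time
$a_2+b_2\le2b_2$, and so is swept. For $k\ge3$ the point $x_0$ lies in $\sB_k$.
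The level that contains it and all the levels above are visited before time $b_k$,
and so are swept. By \eqref{eq:prefix}, the levels below lie in
$\sA_2\cup\dots\cup\sA_{k-1}$, which is covered.

\smallskip
\noindent\textbf{Step 3.} \emph{The tower $\sC_{K-1}$ is covered.} The point $x_0$
lies in the first passage of $\sB_K$ through $\sB_{K-1}$. By Lemma~\ref{lem:loop}
its orbit then climbs $\sC_{K-1}$ before reaching the top of $\sB_K$, and hence
before time $b_K$. So every level of $\sC_{K-1}$ is swept.

\smallskip
The four towers of stage $K-1$ fill $[0,1)$, which completes the proof.
\end{proof}

\section{Copies of the model at small scales}\label{sec:copy}

From now on $\pi$ is a fixed permutation of genus at least two. We show that if
the induction of $T$ passes close to the model, then a definite proportion of the
orbits of $T$ approximate all targets at the corresponding scale.

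The \emph{Rauzy class} of $\pi$ is the set of permutations reachable from it by
paths. We use the following standard facts \cite{Rau,Vee,Yoc}. Any two members of
the class are joined by a path, and they have the same genus. Each member carries
a loop whose matrix has positive entries. The class contains a \emph{standard}
permutation $\pi_*$, meaning that the first letter of each row is the last letter
of the other row.

\begin{lem}\label{lem:pattern}
There are four letters on which $\pi_*$ restricts to $\pi_4$.
\end{lem}

\begin{proof}
Let $\sA$ and $\sD$ be the first and last letters of the top row. Suppose that the
other letters appear in the same order in both rows. Then the row of $\Omega$
indexed by any one of them is the sum of the rows indexed by $\sA$ and $\sD$, and
the genus is one. So two of the other letters appear in opposite orders, and we
call them $\sB$ and $\sC$.
\end{proof}

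Fix a loop $\gamma_0$ at $\pi_*$ with positive matrix. Let
$\gamma_*=\gamma_0\gamma_0$, and let $\kappa$ be the sum of the entries of
$M_{\gamma_*}$. Call a path starting at $\pi$ \emph{prepared} if it ends with
$\gamma_*$.

Suppose that $\lam\in\Delta$ follows a prepared path. We write $H$ for the largest
height, $\ell=|\lam'|$ for the length of the base, and
$\bar\lam=\lam'/\ell\in\Delta$. The levels of the shorter path obtained by
deleting the final $\gamma_*$ will be called \emph{blocks}. Since $M_{\gamma_*}$
is positive, and by \eqref{eq:area},
\begin{equation}\label{eq:bal}
H/\kappa\le h_\al\le H\quad\text{for all }\al,\qquad1/H\le\ell\le\kappa/H .
\end{equation}
Furthermore, each block is a union of at most $\kappa$ levels, among which there
is at least one from each tower.

For $L\ge10$, let $\lam^L\in\overline\Delta$ be the vector whose coordinates
$\sA,\sB,\sC,\sD$ are the lengths given by Proposition~\ref{prop:model}, and whose
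other coordinates are zero.

\begin{prop}[Covering at one scale]\label{prop:copy}
Let $L\ge\max(10,\kappa)$, $N=N(L)$ and $r=N^{-3}$. Suppose that $\lam\in\Delta$
follows a prepared path, and that $\|\bar\lam-\lam^L\|_1\le r$. Then every block
contains an interval of length at least $2r\ell/d^2$ all of whose points $x$ have
the following property. For every $y\in[0,1]$ there is an integer $n$ with
\begin{equation}\label{eq:cover}
H/\kappa\le n\le3NH\qquad\text{and}\qquad n\,|T^nx-y|\le15\kappa/L .
\end{equation}
\end{prop}

\begin{proof}
Let $\bar T=T_{\pi_*,\bar\lam}$ be the first return map rescaled to $[0,1)$, with
intervals $\bar I_\al$. In this proof $I_\al$ denotes an interval of the model
$S$. For $\al\in\{\sA,\sB,\sC,\sD\}$, the endpoints of $\bar I_\al$ are within $r$
of those of $I_\al$. The translations applied to them by $\bar T$ and $S$ also
differ by at most $r$. The orbit of $x_0$ stays at distance at least $1/(2N)$ from
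the endpoints of the $I_\al$, and $(N+1)r<1/(2N)$. By induction on $i$ we get, for
$|\bar x-x_0|\le r$ and $0\le i<N$,
\begin{equation}\label{eq:shadow}
|\bar T^i\bar x-S^ix_0|\le(i+1)r,\qquad
S^ix_0\in I_\al\ \Longrightarrow\ \bar T^i\bar x\in\bar I_\al .
\end{equation}

The preimage of an interval under $\bar T$ is a union of at most $d$ intervals,
each contained in one $\bar I_\beta$. So there is an interval $W$, contained in
some $\bar I_\beta$ and of length at least $2r/d^2$, with
$\bar T^2W\subset[x_0-r,x_0+r]$. Every block contains a level of the tower
$\beta$. Hence it contains one of the intervals $T^j(\ell W)$, $0\le j<h_\beta$.
Let $x$ belong to such an interval. The second visit of its orbit to the base at a
positive time occurs at a time $n_0\in[H/\kappa,2H]$, and at a point $\ell\bar x$
with $|\bar x-x_0|\le r$.

Now let $y\in[0,1]$. It lies in the closure of a block. The levels of the towers
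other than $\sA,\sB,\sC,\sD$ have length at most $r\ell$, and the block contains at
most $\kappa$ of them. So $y$ is within $\kappa r\ell$ of a point $\tilde y$ in the
closure of a level $T^j(\ell\bar I_\al)$, with $\al\in\{\sA,\sB,\sC,\sD\}$. The
translation $T^j$ carries some point $\ell y'$ of the closure of $\ell\bar I_\al$
to $\tilde y$, and $y'$ is within $r$ of a point of $\overline{I_\al}$. Let $i<N$
be the time that Proposition~\ref{prop:model} provides for that point.

By \eqref{eq:shadow}, after $i$ further returns the orbit of $x$ is at
$\ell\,\bar T^i\bar x\in\ell\bar I_\al$. Then $j$ more steps bring it to the level
$T^j(\ell\bar I_\al)$. This happens at a time $n$ with
\[
n_0\le n\le2H+iH+H\le3(i+1)H .
\]
Since $N\ge\max(\kappa+1,2L)$,
\[
|T^nx-y|\le\ell\Big(\frac4{L(i+1)}+(N+1+\kappa)r\Big)\le\frac{5\ell}{L(i+1)} .
\]
Together with $\ell\le\kappa/H$, this gives \eqref{eq:cover}.
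\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We let $\lam$ be uniformly distributed in $\Delta$, and show that
Proposition~\ref{prop:copy} applies at infinitely many scales, with $L$ growing at
the required rate.

\subsection{Returns of the induction}
For almost every $\lam$ the induction can be continued forever and the heights
tend to infinity. Conditionally on a finite initial path with heights $h$, the
vector $\bar\lam=\lam'/|\lam'|$ has a density on $\Delta$ proportional to
$(\sum_\al h_\al\bar\lam_\al)^{-d}$. This follows from \eqref{eq:area} and
$\det M_\gamma=1$. In particular, by \eqref{eq:bal}, after a prepared path the
density is at least $\kappa^{-d}$ with respect to the uniform probability measure.

We also need the following estimate of Avila, Gou\"ezel and Yoccoz
\cite[Section~5]{AGY}.

\begin{thm}[Avila--Gou\"ezel--Yoccoz]\label{thm:agy}
There are $C,\delta>0$, depending on $\gamma_*$, with the following property.
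Condition on any finite initial path, and let $H$ be its largest height. For
$t>1$, the probability that some finite continuation of the path not containing
$\gamma_*$ produces a height larger than $tH$ is at most $Ct^{-\delta}$.
\end{thm}

Let $\tau_0=0$. Let $\tau_{k+1}$ be the first time at which the moves made after
time $\tau_k$ contain a copy of $\gamma_*$. For $k\ge1$ the path up to time
$\tau_k$ is prepared, and we denote its data by $H_k$, $\ell_k$ and $\bar\lam_k$.

\begin{lem}\label{lem:growth}
There is a constant $C_1\ge1$ such that, for almost every $\lam$, all the $\tau_k$
are finite, $\ell_{k+1}\le\ell_k/2$, $H_k\ge2^k$, and $H_{k+1}\le k^{C_1}H_k$ for
all large $k$. In particular $\log\log H_k\sim\log k$.
\end{lem}

\begin{proof}
The $\tau_k$ are finite by Theorem~\ref{thm:agy}. Positivity of $M_{\gamma_*}$
gives $\ell_k\ge d\,\ell_{k+1}$, and then $H_k\ge1/\ell_k\ge2^k$. One move at most
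doubles the largest height. So by Theorem~\ref{thm:agy} the event
$H_{k+1}>2k^{2/\delta}H_k$ has probability at most $Ck^{-2}$, and the
Borel--Cantelli lemma applies.
\end{proof}

The \emph{simplex} of a path $\gamma$ is the set of vectors in $\Delta$ that
follow it. Nonnegative matrices do not expand the Hilbert projective metric, and a
positive matrix contracts it uniformly and has bounded image. Hence there is
$\vartheta<1$ such that
\begin{equation}\label{eq:contract}
\begin{gathered}
\text{the simplex of a path containing $k$ disjoint copies of $\gamma_*$}\\
\text{has diameter $O(\vartheta^k)$.}
\end{gathered}
\end{equation}

\subsection{Two applications of the Borel--Cantelli lemma}
We use L\'evy's conditional form of the lemma \cite[Chapter~VII]{Nev}. If
$(\mathcal F_j)$ is a filtration and $X_j\in[0,1]$ is
$\mathcal F_{j+1}$-measurable, then $\sum X_j=\infty$ almost surely on the event
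$\sum\mathbb E(X_j\mid\mathcal F_j)=\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat one value $0<s<1$. By compactness of $[0,1]$, the conclusion
says that for all $m\ge3$ finitely many of the open intervals with centre $T^nx$
and radius $1/(mn(\log\log n)^s)$, $n\ge m$, cover $[0,1]$. This is a Borel
condition on $(\lam,x)$, so we may fix $\lam$ first and then $x$.

Fix $\sigma\in(s,1)$. For large $j$ put
\[
L_j=\lceil(\log j)^\sigma\rceil,\qquad N_j=N(L_j),\qquad r_j=N_j^{-3}.
\]
Since $\log N_j=O(L_j\log^2L_j)=o(\log j)$, we have $r_j=j^{-o(1)}$. Call $j$
\emph{good} for $\lam$ if the simplex of the path between the times $\tau_{j^2}$
and $\tau_{(j+1)^2}$ lies within $\ell^1$-distance $r_j$ of $\lam^{L_j}$. This
simplex contains $\bar\lam_{j^2}$. So if $j$ is good,
Proposition~\ref{prop:copy} applies at time $\tau_{j^2}$ with $L=L_j$.

\smallskip
\noindent\textbf{Claim 1.} \emph{For almost every $\lam$, we have
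$\sum_{j\text{ good}}r_j=\infty$.}

Let $\mathcal F_j$ be generated by the path up to time $\tau_{j^2}$. The event
that $j$ is good belongs to $\mathcal F_{j+1}$. By \eqref{eq:contract}, for large
$j$ it occurs as soon as $\|\bar\lam_{j^2}-\lam^{L_j}\|_1\le r_j/2$. That ball
contains the image of $\Delta$ under the homothety with centre $\lam^{L_j}$ and
ratio $r_j/4$. So the conditional probability that $j$ is good, given
$\mathcal F_j$, is at least $\kappa^{-d}(r_j/4)^{d-1}$. As $\sum r_j^d=\infty$,
the claim follows from L\'evy's lemma.

\smallskip
Fix $\lam$ satisfying Claim~1 and Lemma~\ref{lem:growth}.

\smallskip
\noindent\textbf{Claim 2.} \emph{For almost every $x$ there are infinitely many
good $j$ such that $x$ has the property in Proposition~\ref{prop:copy} at time
$\tau_{j^2}$, with $L=L_j$.}

Let $\mathcal Q_j$ be the partition of $[0,1)$ into the blocks at time
$\tau_{j^2}$. Its atoms have length at most $\kappa\ell_{j^2}$. The partition
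$\mathcal Q_{j+1}$ refines it, and has atoms of length at most
$\kappa\ell_{(j+1)^2}\le\kappa4^{-j}\ell_{j^2}$. Let $j$ be good and large. Each
atom of $\mathcal Q_j$ contains an interval of length at least
$2r_j\ell_{j^2}/d^2$ whose points have the required property. At least half of
this interval is made of atoms of $\mathcal Q_{j+1}$, because $r_j=j^{-o(1)}$. Let
$E_j$ be the union of all these atoms. Its relative measure in every atom of
$\mathcal Q_j$ is at least $r_j/(\kappa d^2)$. By Claim~1 and L\'evy's lemma,
almost every $x$ lies in infinitely many of the $E_j$.

\smallskip
Take $x$ and a large $j$ as in Claim~2. By Lemma~\ref{lem:growth} we have
$\log\log(3N_jH_{j^2})\le3\log j$. So for every $y\in[0,1]$ there is
$n\ge H_{j^2}/\kappa$ with
\[
n(\log\log n)^s\,|T^nx-y|\le15\kappa\,\frac{(3\log j)^s}{(\log j)^\sigma}.
\]
As $j\to\infty$, the right-hand side tends to zero and $H_{j^2}$ tends to
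infinity.
\end{proof}

\section{Flows and generic orbits}\label{sec:appl}

We now derive the two remaining positive statements of the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
We use zippered rectangles \cite{Vee,Yoc}. Almost every surface $X$ in the stratum
has no vertical saddle connection, and contains a horizontal segment $I$ whose
first return map is, up to scaling, some $T_{\pi,\lam}$ with $\pi$ of the same
genus as $X$. The return times take finitely many positive values. A null set of
vectors $\lam$ corresponds to a null set of surfaces. So for almost every $X$ and
almost every $x\in X$, the trajectory of $x$ is infinite and first meets $I$ at a
point that satisfies the conclusion of Theorem~\ref{thm:main}. Its $n$-th
subsequent visit to $I$ occurs at a time comparable to $n$.

Let $y\in X$. Every infinite vertical half-leaf is dense. So $y$ is joined to an
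interior point $y_1$ of $I$ by a vertical segment that contains no singularity
except possibly $y$. An infinite trajectory that crosses $I$ at a small enough
distance $\epsilon$ from $y_1$ runs alongside this segment. It therefore passes
within $\epsilon$ of $y$, a bounded time earlier or later. It remains to apply
Theorem~\ref{thm:main} to the target $y_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:baire}]
Fix $0<s<1$ and $m\ge2$. Let $O_{s,m}$ be the set of $(\lam,x)$ for which there is
$n_1$ such that
\begin{itemize}
\item none of $x,Tx,\dots,T^{n_1}x$ is an endpoint of an exchanged interval;
\item the open intervals with centre $T^nx$ and radius $1/(mn(\log n)^s)$, for
$m\le n\le n_1$, cover $[0,1]$.
\end{itemize}
This set is open. By Baire's theorem it is enough to show that it is dense.

Let $U\subset\Delta$ and $V\subset[0,1)$ be open and nonempty. Follow a typical
vector of $U$ up to time $\tau_k$, with $k$ large. By \eqref{eq:contract} we obtain
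a prepared path whose simplex lies in $U$. For every $\lam$ in this simplex the
blocks have length at most $\kappa2^{-k}$, and $H\ge2^k$. So we may assume that
$V$ contains a block and that $H/\kappa\ge m$.

With the path fixed, $\log(3N(L)H)=O(L\log^2L)$. We may therefore choose $L$ so
large that
\[
15\kappa\,\big(\log(3N(L)H)\big)^s<L/m .
\]
As $\lam$ ranges over the simplex of the path, $\bar\lam$ ranges over all of
$\Delta$. Hence Proposition~\ref{prop:copy} applies to some $\lam\in U$. It gives
an interval of points $x\in V$ that satisfy the second condition, with
$n_1=3N(L)H$. All but finitely many of them satisfy the first.
\end{proof}

\section{Targets that survive}\label{sec:sharp}

In this section we prove Theorem~\ref{thm:sharp}. The point is that a covering
needs a long stretch of the induction without $\gamma_*$, and
Lemma~\ref{lem:growth} limits the length of such stretches.

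\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\lam$ satisfy Lemma~\ref{lem:growth}. Consider the towers at the midpoint of
the copy of $\gamma_*=\gamma_0\gamma_0$ that ends at time $\tau_k$. The first
$\gamma_0$ makes their heights comparable to one another, and the second does the
same for their widths. By \eqref{eq:area}, there is $R\ge1$, depending only on
$\gamma_0$, such that all these heights lie in $[H_k/R,H_k]$ and all these widths
lie in $[1/(RH_k),R/H_k]$.

By \eqref{eq:bal} and Lemma~\ref{lem:growth} we have $H_{k+e}\ge2^eH_k/\kappa$ for
all $e\ge1$. Fix $e$ with $2^e\ge24\kappa R^2$. Put $G_i=H_{ei}$, and let
$\mathcal P_i$ be the partition into the levels just described, for $k=ei$. For
large $i$, the ratio $\rho_i=G_{i+1}/G_i$ satisfies
\[
24R^2\le\rho_i\le i^{C_2},
\]
where $C_2\ge1$ does not depend on $\lam$. Put $\theta=1/(24R^3)$. Fix $c>0$ with
$24RC_2c/\theta<1/(2R^2)$, and let $\psi(n)=c/(n\log\log n)$. Let $x\in[0,1)$, and
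let $U_n$ be the open interval with centre $T^nx$ and radius $\psi(n)$.

\smallskip
\noindent\textbf{Claim.} \emph{For large $i$, every $P\in\mathcal P_i$ contains an
atom of $\mathcal P_{i+1}$ whose closure meets none of the intervals $U_n$ with
$\theta G_i<n\le\theta G_{i+1}$.}

For such $n$ we have $\psi(n)\le2c/(n\log i)<1/(RG_i)$. So $U_n$ can meet
$\overline P$ only if $T^nx$ lies in $P$ or in one of the two adjacent atoms. Fix
one of these three atoms, and let $n_1<\dots<n_V$ be the times in our range at
which the orbit visits it. Two visits to a level are separated by at least the
height of its tower, and hence by at least $G_i/R$. Therefore
\[
n_v\ge v\theta G_i,\qquad V\le1+R\theta\rho_i\le\rho_i .
\]
The interval $U_n$ meets the closures of at most $2+2RG_{i+1}\psi(n)$ atoms of
$\mathcal P_{i+1}$. Summing over the visits to the three atoms, the number of atoms
of $\mathcal P_{i+1}$ in $P$ that are excluded is at most
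\[
6+6R\theta\rho_i+\frac{12Rc\,\rho_i}{\theta}\cdot\frac{1+\log\rho_i}{\log i}
\le\frac{\rho_i}{2R^2}+\frac{24RC_2c}\theta\,\rho_i<\frac{\rho_i}{R^2}.
\]
But $P$ contains at least $\rho_i/R^2$ atoms of $\mathcal P_{i+1}$. This proves the
claim.

\smallskip
The claim yields a nested sequence of closed intervals. Their common point $y$
satisfies $|T^nx-y|\ge\psi(n)$ for all large $n$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} does not hold for every minimal interval exchange. If the
path of $\lam$ ends with $\gamma_0$ repeated forever, the ratios $\rho_i$ are
bounded. The same count then works with $\psi(n)=c/n$ for a small $c$, so every
orbit has a badly approximable target.
\end{rem}

\begin{rem}
The hypothesis on the genus is also needed. In genus one, $T$ is the first return
map of a linear flow on a torus to a segment. The flow carries a small piece of
this segment to an arc of a closed transversal geodesic, on which the return map
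is a rotation. Distances and return times change only by bounded factors. The
badly approximable targets of a rotation are dense \cite{Tse}, so every orbit of
$T$ has one.
\end{rem}

\end{document}
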